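\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\z}{\mathfrak z}
\newcommand{\W}{\mathcal W}
\newcommand{\M}{\mathcal M}
\newcommand{\K}{\mathcal K}
\newcommand{\X}{\mathcal X}
\newcommand{\V}{\mathcal V}
\newcommand{\Y}{\mathcal Y}
\newcommand{\bL}{\mathbf L}
\newcommand{\bM}{\mathbf M}
\newcommand{\hW}{\widehat W}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\ket}[1]{|#1\rangle}

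\title{Logarithmic extensions of the minimal models of type $ADE$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We extend the triplet $W$-algebra $\W_{p_+,p_-}$ from $\mathfrak{sl}_2$ to all simply laced Lie algebras. For every minimal model of a principal $W$-algebra of type $ADE$ we construct a $C_2$-cofinite vertex operator algebra which is a non-split extension of the minimal model by a simple ideal. We compute its character and show that it has logarithmic modules of $L_0$-nilpotent rank at least three.
\end{abstract}

\section{Introduction}

Let $\g$ be a simply laced simple Lie algebra of rank $\ell$ and Coxeter number $h$, and fix coprime integers $p_+,p_-\geq h$. At the level $k=-h+p_+/p_-$, the universal principal $W$-algebra $\W^k(\g)$ has central charge
\[
c=\ell\Bigl(1-h(h+1)\frac{(p_+-p_-)^2}{p_+p_-}\Bigr).
\]
Its simple quotient $\W_k(\g)$ is the minimal model of \cite{FKW}, which is $C_2$-cofinite and rational by Arakawa \cite{Ar2,Ar3}.

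For $\g=\mathfrak{sl}_2$, Feigin, Gainutdinov, Semikhatov and Tipunin \cite{FGST} found a logarithmic extension of the minimal model, the triplet $W$-algebra $\W_{p_+,p_-}$. It fits into a non-split exact sequence
\begin{equation}\label{rankone}
0\to\X^+_{1,1}\to\W_{p_+,p_-}\to\W_k(\mathfrak{sl}_2)\to0
\end{equation}
with $\X^+_{1,1}$ simple. Adamovi\'c--Milas \cite{AM1} (for $p_+=2$) and Tsuchiya--Wood \cite{TW} proved that it is $C_2$-cofinite. Its rank three modules and fusion rules are studied in \cite{GRW,Na1,Na2}, and its automorphism group in \cite{MS}. It is the standard example of a $C_2$-cofinite algebra whose tensor category is not rigid.

One would like such an extension for every minimal model. Adamovi\'c and Milas raise this for a general root lattice in \cite[Section 4]{AM2}, but treat only rank one. The higher rank algebras of Feigin--Tipunin \cite{FT} belong to $p_+=1$, where there is no minimal model. Kernels of screening operators are expected to be $C_2$-cofinite rather generally \cite[Section 1.2.2]{CLR}. In another direction, $C_2$-cofinite simple $W$-algebras outside the minimal series are found in \cite{AMo,AV} and predicted in \cite{SYZ}. We are not aware of an analogue of \eqref{rankone} in higher rank.

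Our aim is to construct this analogue. For all $\g$ and $p_\pm$ as above we define a vertex operator algebra $\M=\M_{p_+,p_-}(\g)$ of CFT type, which is $\W_{p_+,p_-}$ for $\g=\mathfrak{sl}_2$, and prove the following for $\ell\geq2$ (Theorem \ref{main}).
\begin{enumerate}
\item $\M$ is $C_2$-cofinite, and there is a non-split exact sequence
\[
0\to\X\to\M_{p_+,p_-}(\g)\to\W_k(\g)\to0,
\]
where $\X$ is a simple ideal with $\X\cdot\X=\X$.
\item The character of $\M$ is an explicit theta series with quadratic coefficients.
\item $\M$ has a module on which $L_0$ has a Jordan block of size at least three.
\end{enumerate}
The construction starts from the unique quotient $\K$ of $\W^k(\g)$ of length two. In types $D$ and $E$ we show that $\K$ is already $C_2$-cofinite, and we take $\M=\K$. In type $A$ no non-simple quotient of $\W^k(\g)$ is $C_2$-cofinite. There $\M$ is the kernel of two screening operators on the tensor product of the $\mathfrak{sl}_{n-1}$ minimal model and a rank one lattice algebra, and $\K$ is its neutral part. The two cases are distinguished by whether the affine Dynkin diagram is a tree.

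We do not classify the simple $\M$-modules or determine their fusion rules, and we do not treat non-simply laced $\g$.

The sections are arranged as follows.

In Section \ref{secFock} we collect the known results that we use on free fields and principal $W$-algebras.

In Section \ref{secSub} we compute the classes of the simple modules in the subregular cell. This rests on Lusztig's description of the cell \cite{Lu}. For $\g$-integrable modules the coefficients were found by Bezrukavnikov--Kac--Krylov \cite{BKK}, using the same Weyl group representations. We need all elements of the cell and include a short proof.

In Section \ref{secLevi} we show that a quotient of $\W^k(\g)$ which is not $C_2$-cofinite maps to the minimal model of a proper Levi subalgebra, and we estimate the character of the image. The first step is an analogue of completion along a stratum as in \cite{BE}. Growth of characters is also used to restrict associated varieties in \cite{ADS}.

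In Section \ref{secDE} we treat types $D$ and $E$. At integer levels, similar non-simple quotients of affine vertex algebras occur in \cite{AMo}. In Section \ref{secA} we treat type $A$.

In Section \ref{secLog} we compute the characters and deduce the existence of logarithmic modules and the first properties of the tensor category.

\section{Fock modules and principal $W$-algebras}\label{secFock}

We identify the Cartan subalgebra $\h$ with its dual so that roots have square length $2$. We write $Q\subset P$ for the root and weight lattices, $\alpha_i$ and $\varpi_i$ for the simple roots and fundamental weights, $\theta$ for the highest root and $\rho$ for the Weyl vector. The Weyl group is $W$, and $\epsilon$ is the sign character. We put $N=p_+p_-$, $\W^k=\W^k(\g)$ and $\W_k=\W_k(\g)$.

\subsection{Vertex algebra conventions}

Let $V$ be a vertex operator algebra and $M$ a module. For subspaces $A\subset V$ and $C\subset M$, let $A\cdot C$ be the span of all $a_{(j)}u$ with $a\in A$, $u\in C$, $j\in\Z$. Then $V\cdot C$ is the submodule generated by $C$, and locality gives $A\cdot(B\cdot C)=B\cdot(A\cdot C)$. Submodules of $V$ are ideals. If $V$ and $M$ are simple, then by \cite[Proposition 11.9]{DL}
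\begin{equation}\label{domain}
Y(a,z)u\neq0\qquad\text{for all }a\neq0,\ u\neq0.
\end{equation}

Let $F^pM$ be Li's decreasing filtration \cite{Li}. It satisfies $F^0M=M$, $F^1M=C_2(M)$ and $a_{(j)}F^pM\subset F^{p-j-1}M$ for all $j\in\Z$. The differential algebra $\gr V$ is generated by $R_V=V/C_2(V)$, and the $\gr V$-module $\gr M$ is generated by $M/C_2(M)$.

For a $\W^k$-module $M$, let $C_1(M)$ be the span of the $w_{(-j)}u$ with $j\geq1$ and $w\in\W^k$ of positive weight. We call $M$ $C_1$-cofinite if $\dim M/C_1(M)<\infty$. Then $M/C_2(M)$ is finite over $R_{\W^k}$. Characters are $\ch M(\tau)=\operatorname{tr}_Mq^{L_0-c/24}$ with $q=e^{2\pi i\tau}$.

\subsection{Free field theory}

Set $\kappa_+=\sqrt{p_-/p_+}$ and $\kappa_-=-\sqrt{p_+/p_-}$. Let $\pi$ be the Heisenberg vertex algebra of $\h$, and let $F_\mu$ be the Fock module generated by $\ket\mu$. We choose the conformal vector so that $\ket\mu$ has weight $\frac12(\mu,\mu)-(\kappa_++\kappa_-)(\rho,\mu)$. For $\xi,\xi'\in\h$ put
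\[
F[\xi,\xi']=F_{\kappa_+(\rho-\xi)+\kappa_-(\rho-\xi')},\qquad
\ch F[\xi,\xi']=\frac{q^{|p_-\xi-p_+\xi'|^2/2N}}{\eta(\tau)^\ell}.
\]

Let $\fl=\fl'\oplus\z$ be a standard Levi subalgebra, with center $\z$, Weyl group $W_\fl$ and Weyl vector $\rho_\fl$. Let $\W^k(\fl')$ be the tensor product of the universal principal $W$-algebras of the simple factors of $\fl'$, each at the shifted level $p_+/p_-$. Let $\W_k(\fl')$ be its simple quotient, a tensor product of minimal models. Put $\W^k(\fl)=\W^k(\fl')\otimes\pi_\z$, where $\pi_\z$ is the Heisenberg algebra of $\z$.

\begin{prop}[\cite{FB,ACL,Ge}]\label{miura}
\mbox{}
\begin{enumerate}
\item The Miura maps give conformal embeddings $\W^k\subset\W^k(\fl)\subset\pi$.
\item $\W^k(\fl)$ is freely generated by $\ell$ homogeneous fields whose images in $R_\pi=\C[\h]$ are basic invariants of $W_\fl$. In particular $R_{\W^k}=\C[\h]^W$.
\item $\W^k$ is annihilated by the residues of the vertex operators $Y(\ket{\kappa_\pm\alpha_i},z)$.
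\item The highest weights of $\W^k$ correspond to the $W$-orbits in $\h$, and that of $F[\xi,\xi']$ corresponds to the orbit of $\kappa_+\xi+\kappa_-\xi'$.
\end{enumerate}
\end{prop}

\subsection{Highest weight modules}

For a module $M$ with finite-dimensional weight spaces and weights bounded below, let $[M]$ be the formal sum of its composition factors. A Fock module has the same class as the Verma module of the same highest weight. Indeed, the two are isomorphic for generic $\mu$. The traces of products of modes on their graded pieces are polynomials in $\mu$, and these traces determine the class.

The affine Weyl group $\hW=W\ltimes Q$ acts on $\h$ by $t_\gamma\xi=\xi+p_+\gamma$. Its Coxeter generators are $s_0=t_\theta s_\theta$ and $s_1,\dots,s_\ell$, and its Kazhdan--Lusztig polynomials are denoted $P_{x,y}$. For $x\in\hW$, let $\bM(x)$ and $\bL(x)$ be the Verma module and the simple module with the highest weight of $F[x\rho,\rho]$.

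These highest weights are distinct. If $w(p_-x\rho-p_+\rho)=p_-x'\rho-p_+\rho$ with $w\in W$, then $w\rho-\rho\in p_-Q$. Since $p_\pm\geq h$, this gives $w=1$ and then $x=x'$.

\begin{thm}[\cite{Ar1,Ar2,Ar3,FKW,KT,KW}]\label{known}
\mbox{}
\begin{enumerate}
\item $[\bM(x)]=\sum_{y}P_{x,y}(1)[\bL(y)]$.
\item $\W_k=\bL(e)$, and the maximal ideal of $\W^k$ is a non-zero quotient of $\bM(s_0)$.
\item If $x\rho$ is dominant, then $\bL(x)$ is $C_1$-cofinite.
\item Let $\xi,\xi'\in P$ be strictly dominant with $(\xi,\theta)<p_+$ and $(\xi',\theta)<p_-$. The simple module with the highest weight of $F[\xi,\xi']$ is a $\W_k$-module, and its class is $\sum_{x\in\hW}\epsilon(x)[F[x\xi,\xi']]$.
\end{enumerate}
\end{thm}

We indicate the sources. Since $p_-\geq h$, Drinfeld--Sokolov reduction is exact on the block of $k\Lambda_0$ and sends its Verma and simple modules to the $\bM(x)$ and $\bL(x)$ \cite[Section 8]{Ar1}. So (1) and (2) follow from the corresponding results for $\widehat\g$ in \cite{KT} and \cite{KW}. In (3), $\bL(x)$ is the reduction of a quotient of a Weyl module, and \cite[Section 4]{Ar2} applies. For (4) see \cite{FKW,Ar1,Ar3}.

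By (2), the maximal ideal of $\W^k$ has a unique maximal submodule $J$.

\begin{dfn}
We set $\K=\W^k/J$. Thus there is a non-split exact sequence
\[
0\to\bL(s_0)\to\K\to\W_k\to0.
\]
\end{dfn}

Every non-zero, non-simple quotient of $\W^k$ surjects onto $\K$. The lowest weight of $\bL(s_0)$ is $(p_+-h+1)(p_--h+1)$.

\subsection{Theta series}

For a function $f$ on $Q$ we set
\[
\Theta[f](\tau)=\sum_{w\in W,\,\gamma\in Q}\epsilon(w)f(\gamma)\ch\bM(t_\gamma w)
=\frac1{\eta(\tau)^{\ell}}\sum_{w,\gamma}\epsilon(w)f(\gamma)\,q^{|N\gamma+p_-w\rho-p_+\rho|^2/2N}.
\]
In particular $\ch\W_k=\Theta[1]$.

\begin{lem}\label{poisson}
Let $f=1$ and $d=0$, or let $f$ be the sum of a non-zero multiple of $|\gamma|^2$ and a periodic function, and $d=2$. Then for $t>0$
\[
\Theta[f](it)=\eta(i/t)^{-\ell}\sum_{j=0}^dt^{-j}A_j(e^{-2\pi/t}),
\]
where the $A_j$ are series in non-negative rational powers with bounded denominators. The series $A_d$ is non-zero, with lowest exponent $|\rho|^2/2N$.
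\end{lem}

\begin{proof}
Let $R$ be a polynomial of degree $d$ with top part $R_d$. Poisson summation and $\eta(i/t)=\sqrt t\,\eta(it)$ give
\[
\frac1{\eta(it)^\ell}\sum_{v\in v_0+NQ}R(v)e^{-\pi t|v|^2/N}
=\frac{C}{\eta(i/t)^\ell}\sum_{\beta\in P}\widetilde R(\beta,t^{-1})e^{2\pi i(\beta,v_0)/N}e^{-\pi|\beta|^2/Nt}.
\]
Here $C>0$, and $\widetilde R$ is a polynomial of degree $d$ in $t^{-1}$ with top coefficient $R_d(-i\beta)$. A periodic function is constant on the cosets of a sublattice, so it contributes only to $A_0$. This proves the expansion.

Put $D(y)=\sum_w\epsilon(w)e^{2\pi i(w\rho,y)}=\prod_{\alpha>0}2i\sin\pi(\alpha,y)$. Then $A_d(\tilde q)$ is a non-zero multiple of
\[
\sum_{\beta\in P}|\beta|^dD(\beta/p_+)e^{-2\pi i(\beta,\rho)/p_-}\,\tilde q^{\,|\beta|^2/2N}.
\]
Singular $\beta$ do not contribute, and the shortest regular weights form the orbit $W\rho$. Their total coefficient is $|\rho|^dD(\rho/p_+)D(-\rho/p_-)$, which is non-zero because $p_\pm\geq h$.
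\end{proof}

\section{The subregular modules}\label{secSub}

From now on $\ell\geq2$, except in Definition \ref{dfnA}. In this section we express the simple modules of the subregular cell in terms of Verma modules.

\subsection{A character formula}

Let $\Gamma$ be the universal cover of the affine Dynkin diagram. In types $D$ and $E$ it is the diagram itself. For $\mathfrak{sl}_n$ it is the line $\Z$, with $a$ lying over $a\bmod n$. For vertices $a,b$ of $\Gamma$ at distance $d(a,b)$, let $y_{a,b}\in\hW$ be the product of the simple reflections along the geodesic from $a$ to $b$, endpoints included. Put $\bL_{a,b}=\bL(y_{a,b})$, so that $\bL_{0,0}=\bL(s_0)$.

The $y_{a,b}$ form the set $\Sigma$ of elements $\neq e$ that have a unique reduced expression. Two pairs give the same element exactly when they differ by a deck transformation. The set $\Sigma$ is a two-sided cell \cite[Proposition 3.8]{Lu}.

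Let $E$ be the vector space with basis $\Lambda_a,\beta_a$ $(a\in\Gamma)$. Define operators $s_i$ on $E$ by
\[
(1-s_i)\Lambda_a=\begin{cases}\beta_a&a\text{ over }i,\\0&\text{otherwise,}\end{cases}\qquad
(1-s_i)\beta_a=\begin{cases}2\beta_a&a\text{ over }i,\\-\beta_{a'}&a'\text{ adjacent to }a,\ a'\text{ over }i,\\0&\text{otherwise.}\end{cases}
\]
So $s_i$ is the product of the commuting simple reflections of $\Gamma$ lying over $i$. The preimage of a subdiagram $I$ with two vertices is a disjoint union of copies of $I$. Hence $E$ is a representation of $\hW$, and its restriction to $W_I$ is a sum of trivial and reflection representations. In particular it does not contain the sign character of $W_I$. We define integers $r_{a,b}(x)$ by
\[
\Lambda_b-x\Lambda_b=\sum_ar_{a,b}(x)\beta_a .
\]

\begin{prop}\label{subreg}
We have
\[
[\bL_{a,b}]=(-1)^{d(a,b)+1}\sum_{x\in\hW}\epsilon(x)r_{a,b}(x)[\bM(x)].
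\]
\end{prop}

\begin{proof}
Put $B_y=\sum_x\epsilon(x)P_{x,y}(1)x\in\Z\hW$. By \cite{KL}, $B_s=1-s$ for a simple reflection $s$, and for $sy>y$
\begin{equation}\label{KLmult}
B_sB_y=B_{sy}+\sum_{z<y,\ sz<z}\mu(z,y)B_z .
\end{equation}
A similar formula holds on the right.

We first show by induction on the length that $B_yE=0$ for $y\notin\Sigma\cup\{e\}$. If $y$ is the longest element of a rank two parabolic subgroup, then $B_y$ is the antisymmetrizer of that subgroup and kills $E$. Otherwise we can write $y=sy'$ or $y=y's$, where $y'$ is shorter and still has several reduced expressions. Every $z$ occurring in \eqref{KLmult} for $y'$, or in its right version, satisfies $z\neq e$ and $z\leq_{LR}y'\leq_{LR}s'$ for some simple reflection $s'$. Since $\Sigma$ is a cell containing $s'$ but not $y'$, we have $z\notin\Sigma$. So $B_{y'}$ and all these $B_z$ kill $E$, and hence so does $B_y$.

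Next let $y=s_{i_1}\cdots s_{i_m}\in\Sigma$ with $m\geq2$, and put $y'=s_{i_1}y$. An element $z\in\Sigma$ occurring in \eqref{KLmult} for $B_{s_{i_1}}B_{y'}$ would begin with $s_{i_1}$, so $s_{i_2}z>z$. By \cite[(2.3.e)]{KL} this forces $z=s_{i_2}y'$, which does not begin with $s_{i_1}$. So there is no such $z$. By induction, $B_y$ acts on $E$ as $(1-s_{i_1})\cdots(1-s_{i_m})$.

It follows that $B_y\Lambda_b=(-1)^{d(a',b)}\beta_{a'}$ if $y=y_{a',b}$, and $B_y\Lambda_b=0$ for all other $y\neq e$.

By Theorem \ref{known}(1), the multiplicity of $\bL(y)$ in $\sum_x\epsilon(x)r_{a,b}(x)[\bM(x)]$ is $\sum_x\epsilon(x)P_{x,y}(1)r_{a,b}(x)$. This vanishes for $y=e$. For $y\neq e$ the element $B_y$ kills the trivial representation, so the multiplicity is minus the coefficient of $\beta_a$ in $B_y\Lambda_b$. The formula follows.
\end{proof}

\subsection{Explicit coefficients}

In types $D$ and $E$, the span of $\Lambda_0$ and the $\beta_a$ is the dual of the affine Cartan subalgebra, with $\beta_0=\delta-\theta$. The formula $t_\gamma\Lambda_0=\Lambda_0+\gamma-\frac12|\gamma|^2\delta$ gives
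\begin{equation}\label{rDE}
r_{0,0}(t_\gamma w)=\tfrac12|\gamma|^2 .
\end{equation}

For $\mathfrak{sl}_n$, write $\gamma=(\gamma_1,\dots,\gamma_n)$ with $\sum\gamma_i=0$. The group $\hW$ acts on $\Z$ by permutations commuting with the shift by $n$. Here $s_i$ exchanges $a$ and $a+1$ for $a\equiv i$, and $t_\gamma(a)=a+n\gamma_a$ for $1\leq a\leq n$. Realizing $\Lambda_b=\sum_{j\leq b}e_j$ and $\beta_a=e_a-e_{a+1}$, we find
\begin{equation}\label{rA}
r_{a,b}(x)=\#\{j\leq b\mid x(j)>a\}-\#\{j\leq b\mid j>a\}.
\end{equation}
Therefore $\delta_{x(b),a}=\delta_{a,b}+r_{a-1,b}(x)+r_{a,b-1}(x)-r_{a-1,b-1}(x)-r_{a,b}(x)$. Proposition \ref{subreg} now gives the following.

\begin{corollary}\label{four}
For $\g=\mathfrak{sl}_n$ and $a,b\in\Z$,
\[
(-1)^{a+b}\sum_{x(b)=a}\epsilon(x)[\bM(x)]
=\delta_{a,b}[\bL(e)]+[\bL_{a-1,b-1}]+[\bL_{a-1,b}]+[\bL_{a,b-1}]+[\bL_{a,b}].
\]
\end{corollary}

\section{Quotients of $\W^k$ and Levi subalgebras}\label{secLevi}

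For a standard Levi subalgebra $\fl$, let $\Y^\fl=\W_k(\fl')\otimes\pi_\z$ be the simple quotient of $\W^k(\fl)$, and let $\K^\fl$ be the image of $\W^k$ in $\Y^\fl$. In this section we show that the algebras $\K^\fl$ control the $C_2$-cofiniteness of the quotients of $\W^k$.

\subsection{Associated varieties}

For $\zeta\in\h$ put $\sigma_\zeta=\exp(\zeta_{(1)})$. Let $\omega_\zeta(a)$ be the coefficient of the vacuum in $\sigma_\zeta a$. On $\pi$, the functional $\omega_\zeta$ is the projection to $R_\pi=\C[\h]$ followed by evaluation at $\zeta$. If $a$ has momentum $\mu$, then $[\zeta_{(1)},Y(a,z)]=Y(\zeta_{(1)}a,z)+z(\zeta,\mu)Y(a,z)$, so
\begin{equation}\label{shift}
\sigma_\zeta Y(a,z)\sigma_\zeta^{-1}=e^{z(\zeta,\mu)}Y(\sigma_\zeta a,z).
\end{equation}
Thus for $\zeta\in\z$, the operator $\sigma_\zeta$ is an automorphism of the vertex algebras $\W^k(\fl)$ and $\Y^\fl$. It does not preserve the weight grading.

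\begin{lem}\label{dense}
Let $\zeta\in\z$ have centralizer $\fl$, and put $A=\W^k(\fl)$. For every $d$, the map $\W^k\to A/A_{>d}$ induced by $\sigma_\zeta$ is surjective. Here $A_{>d}$ is the sum of the weight spaces of weight $>d$.
\end{lem}

\begin{proof}
The map respects Li's filtrations, and the filtration of $A/A_{>d}$ is finite. So it suffices to show that the algebra homomorphism $\gr\W^k\to B:=\gr A/(\gr A)_{>d}$ is surjective.

Let $w^i$ and $u^j$ be the free generators of $\W^k$ and of $A$. In $\C[\h]$ we have $w^i=P_i(u^1,\dots,u^\ell)$ for certain polynomials $P_i$. The algebra $B$ is finite-dimensional and local, and its maximal ideal $\mathfrak m$ is generated by the $\partial^mu^j$. Since $\sigma_\zeta$ acts on $R_A$ as translation by $\zeta$, the image of $\partial^mw^i$ is
\[
\text{constant}+\sum_j\frac{\partial P_i}{\partial u^j}(\zeta)\,\partial^mu^j\pmod{\mathfrak m^2}.
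\]
The Jacobian $\det(\partial P_i/\partial u^j)$ is a non-zero multiple of the product of the positive roots that are not roots of $\fl$. It does not vanish at $\zeta$. So the image generates $B$.
\end{proof}

\begin{prop}\label{variety}
Let $\zeta\in\z$ have centralizer $\fl$, and let $I$ be an ideal of $\W^k$. Then $\omega_\zeta(I)=0$ if and only if $I$ maps to zero in $\Y^\fl$.
\end{prop}

\begin{proof}
The functional $\omega_\zeta$ factors through $\Y^\fl$, which proves one direction.

Conversely, assume $\omega_\zeta(I)=0$. Let $a\in A=\W^k(\fl)$, $b\in I$ and $j\in\Z$. The vacuum coefficient of $a_{(j)}\sigma_\zeta b$ depends only on $a$ modulo $A_{>j+1}$. By Lemma \ref{dense} we may therefore replace $a$ by $\sigma_\zeta w$ with $w\in\W^k$. The coefficient then equals $\omega_\zeta(w_{(j)}b)=0$.

Hence the ideal $A\cdot\sigma_\zeta I$ is proper and maps to zero in $\Y^\fl$. Since $\sigma_\zeta$ is an automorphism of $\Y^\fl$, the ideal $I$ maps to zero as well.
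\end{proof}

The points of $\operatorname{Spec}R_{\W^k/I}\subset\h/W$ are the orbits of those $\zeta$ with $\omega_\zeta(I)=0$. Every $\zeta$ is conjugate to one whose centralizer is a standard Levi subalgebra. So we obtain the following.

\begin{corollary}\label{criterion}
A quotient of $\W^k$ is $C_2$-cofinite if and only if it does not have $\K^\fl$ as a quotient for any $\fl\neq\g$.
\end{corollary}

\subsection{Growth of characters}

Apply Lemma \ref{poisson} to the simple factors of $\fl'$. As $t\to0^+$ we get
\begin{equation}\label{asymp}
\ch\Y^\fl(it)\sim C\,t^{\dim\z/2}\,e^{\pi g_\fl/12t},\qquad g_\fl=\ell-\frac{12|\rho_\fl|^2}{N},\quad C>0.
\end{equation}

\begin{prop}\label{growth}
There are constants $C',m>0$ such that for $0<t\leq1$
\[
C't^{m}\ch\Y^\fl(it)\leq\ch\K^\fl(it)\leq\ch\Y^\fl(it).
\]
\end{prop}

\begin{proof}
Only the first inequality needs proof. Put $\Y=\Y^\fl$. For $\mu\in\z$, let $\Y_\mu$ be the $\Y$-module generated by $\ket\mu$. We first find $\mu$ such that $\ket\mu$ generates $\Y_\mu$ over $\W^k$.

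Identify $\Y_\mu$ with $\Y$ as a vector space, and let $\partial$ be the translation operator of $\Y$. For $a\in\Y$ we have
\[
Y(a,z)\ket\mu=e^{z\partial}\Delta(\mu,z)a,\qquad
\Delta(\mu,z)=\exp\Bigl(\sum_{j\geq1}\frac{(-1)^{j-1}}{j}\mu_{(j)}z^{-j}\Bigr).
\]
Let $\zeta\in\z$ have centralizer $\fl$. On each vector, $\Delta(z\zeta,z)$ is a polynomial in $z^{-1}$ with constant term $\sigma_\zeta$. By Lemma \ref{dense}, for each $d$ the map $\Delta(z\zeta,z):\K^\fl\to\Y/\Y_{>d}$ is surjective for all but finitely many $z$. Choose $z\in\C^\times$ that works for all $d$, and put $\mu=z\zeta$.

The operator $e^{z\partial}$ is invertible on $\Y/\Y_{>d}$, and the homogeneous components of $Y(a,z)\ket\mu$ lie in $\K^\fl\cdot\ket\mu$ for $a\in\K^\fl$. Hence $\K^\fl\cdot\ket\mu=\Y_\mu$.

So $\Y_\mu$ is a highest weight $\W^k$-module. By the PBW theorem, $\Y_\mu=Z+C_1(\Y_\mu)$. Here $Z$ is spanned by the ordered monomials, applied to $\ket\mu$, in the finitely many modes $w^i_{(j)}$ with $0\leq j\leq\operatorname{wt}w^i-2$. Thus $\gr\Y_\mu$ is generated over $\gr\K^\fl$ by the image of $Z$. Since $\operatorname{tr}_Ze^{-2\pi tL_0}$ is bounded by a multiple of a power of $t^{-1}$, the inequality follows.
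\end{proof}

In particular, $\K^\fl$ determines $|\rho_\fl|$. For $\fl\neq\g$ we have $|\rho_\fl|<|\rho|$, so $\K^\fl\neq\W_k$. Therefore
\begin{equation}\label{onto}
\K^\fl\text{ surjects onto }\K\text{ whenever }\fl\neq\g .
\end{equation}

\section{The algebra $\M_{p_+,p_-}(\g)$ in types $D$ and $E$}\label{secDE}

\begin{dfn}
For $\g$ of type $D$ or $E$ we set $\M=\M_{p_+,p_-}(\g)=\K$ and $\X=\bL(s_0)$.
\end{dfn}

\begin{thm}\label{thmDE}
In types $D$ and $E$, the algebra $\M$ is $C_2$-cofinite.
\end{thm}

\begin{proof}
By Proposition \ref{subreg} and \eqref{rDE},
\begin{equation}\label{chDE}
\ch\K=\Theta\bigl[1-\tfrac12|\gamma|^2\bigr].
\end{equation}
Taking the leading term in Lemma \ref{poisson}, we get
\[
\ch\K(it)\sim C''t^{-j}e^{\pi g/12t}\qquad(t\to0^+)
\]
for some $C''\neq0$, $g\in\mathbb R$ and $j\in\{0,1,2\}$.

Suppose that $\K$ is not $C_2$-cofinite. By Corollary \ref{criterion} and \eqref{onto}, $\K=\K^\fl$ for some $\fl\neq\g$. Proposition \ref{growth} and \eqref{asymp} give $g=g_\fl$. The upper bound in that proposition then gives $t^{-j}=O(t^{\dim\z/2})$. This is impossible, since $j\geq0$ and $\dim\z>0$.
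\end{proof}

\section{The algebra $\M_{p_+,p_-}(\g)$ in type $A$}\label{secA}

In this section $\g=\mathfrak{sl}_n$, and $\fl$ is the Levi subalgebra with simple roots $\alpha_2,\dots,\alpha_{n-1}$. Thus $\fl'=\mathfrak{sl}_{n-1}$ and $\z=\C\varpi_1$.

\subsection{Screening operators}

The lattice $Q\cap\z$ is generated by $\gamma_0=n\varpi_1=(n-1,-1,\dots,-1)$. Put $\lambda=-\sqrt N\gamma_0$, and let $V_{\Z\lambda}$ be the lattice vertex algebra. We consider the simple vertex operator algebra
\[
\V=\W_k(\fl')\otimes V_{\Z\lambda}=\bigoplus_{m\in\Z}\V_m,\qquad\V_0=\Y^\fl,
\]
where $\V_m$ has momentum $m\lambda$. The lowest weight of $\V_m$ is
\begin{equation}\label{hm}
h_m=\tfrac12n(n-1)\bigl(Nm^2+(p_--p_+)m\bigr),
\end{equation}
so $\V$ is of CFT type.

The vectors $\ket{\kappa_+\alpha_1}\in F[s_1\rho,\rho]$ and $\ket{\kappa_-\alpha_1}\in F[\rho,s_1\rho]$ generate highest weight $\W^k(\fl)$-modules. Let $U_0^\pm$ be their simple quotients, with highest weight vectors $u_\pm$. The Dynkin labels of $s_1\rho$ on $\fl'$ are $(2,1,\dots,1)$. So $U^\pm_0$ are $\Y^\fl$-modules by Theorem \ref{known}(4). Since
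\begin{equation}\label{pairing}
(\lambda,\kappa_+\alpha_1)=-np_-,\qquad(\lambda,\kappa_-\alpha_1)=np_+
\end{equation}
are integers, shifting the momentum by $\Z\lambda$ gives simple $\V$-modules $U^\pm=\bigoplus_mU^\pm_m$. We define the screening operators
\[
S_\pm:\V_m\to U^\pm_m,\qquad S_\pm(a)=\Res_ze^{zL_{-1}}Y(a,-z)u_\pm .
\]

\begin{dfn}\label{dfnA}
For $n\geq2$ we set $\M=\M_{p_+,p_-}(\mathfrak{sl}_n)=\ker S_+\cap\ker S_-$, and $\M_m=\M\cap\V_m$.
\end{dfn}

For $n=2$ this is the definition of $\W_{p_+,p_-}$. We assume $n\geq3$ in what follows.

The operator $S_\pm$ is the zero mode of $u_\pm$ in the square-zero extension $\V\oplus U^\pm$, so it is a derivation. Hence $\ker S_\pm$ is a vertex subalgebra, and $S_\pm$ commutes with the modes of its kernel. By Proposition \ref{miura}(3) and skew-symmetry, $\K^\fl\subset\M_0$. In particular $\M$ contains the conformal vector, and $S_\pm$ are $\W^k$-module maps.

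\subsection{The structure of $\M$}

\begin{lem}\label{factors}
Put $r=mn(n-1)$. As a $\W^k$-module, $\V_m$ has the class
\[
[\V_m]=\delta_{m,0}[\bL(e)]+[\bL_{r,0}]+[\bL_{r,1}]+[\bL_{r+1,0}]+[\bL_{r+1,1}].
\]
Neither $\bL(e)$ nor $\bL_{r,0}$ is a composition factor of $U_m^+$ or $U_m^-$.
\end{lem}

\begin{proof}
Put $t=t_{m\gamma_0}$. The modules $\V_m$, $U_m^+$ and $U^-_m$ have the $\W^k(\fl)$-highest weights of $F[t\rho,\rho]$, $F[ts_1\rho,\rho]$ and $F[t\rho,s_1\rho]$. Let $\hW_\fl\subset\hW$ be the affine Weyl group of $\fl'$. Apply Theorem \ref{known}(4) to $\fl'$ and restrict to $\W^k$. By Proposition \ref{miura}(4), $F[\xi,s_1\rho]$ and $F[s_1\xi,\rho]$ have the same class. So the three classes are
\[
\sum_{x\in\hW_\fl}\epsilon(x)[\bM(xt)],\qquad\sum_{x\in\hW_\fl}\epsilon(x)[\bM(xts_1)],\qquad\sum_{x\in\hW_\fl}\epsilon(x)[\bM(s_1xt)].
\]
The group $\hW_\fl$ is the stabilizer of $1\in\Z$, it commutes with $t$, and $t(1)=r+1$. So these are the left-hand sides of Corollary \ref{four} for $(a,b)=(r+1,1)$, $(r+1,2)$ and $(r+2,1)$.

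This gives $[\V_m]$. The factors $\bL_{a,b}$ of $U^+_m$ have $b\in\{1,2\}$, and those of $U_m^-$ have $a\in\{r+1,r+2\}$. Since $n\geq3$ divides $r$, none of them is $\bL_{r,0}$.
\end{proof}

\begin{prop}\label{pieces}
We have $\M_0=\K^\fl=\K$, and $\M_m\simeq\bL_{mn(n-1),0}$ for $m\neq0$.
\end{prop}

\begin{proof}
By Lemma \ref{factors}, $\M_m$ has the composition factor $\bL_{r,0}$, and $\M_0$ also has the factor $\bL(e)$. In particular $\M_m\neq0$ for all $m$. Put $A^\pm_m=\V_m\cap\ker S_\pm$. We claim that
\begin{equation}\label{chain}
\M_m\subsetneq A^-_m\subsetneq A_m^-+A_m^+\subsetneq\V_m .
\end{equation}

By \eqref{pairing}, $Y(\ket\lambda,z)u_-$ has no pole, so $S_-\ket\lambda=0$. On the other hand, write $u_+=v\otimes\ket\nu$ with $0\neq\nu\in\z$. The component of $e^{zL_{-1}}Y(\ket\lambda,-z)u_+$ along $v$ is a non-zero multiple of
\[
z^{-np_-}\exp\Bigl(\sum_{j\geq1}\nu_{(-j)}z^j/j\Bigr)\ket{\lambda+\nu}.
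\]
Its residue is non-zero, so $S_+\ket\lambda\neq0$.

Take $0\neq b\in\M_{m-1}$. All $b_{(j)}\ket\lambda$ lie in $A_m^-$. By \eqref{domain}, $S_+(b_{(j)}\ket\lambda)=b_{(j)}S_+\ket\lambda$ is non-zero for some $j$. Hence $A_m^-\not\subset A_m^+$. Using $\ket{-\lambda}$ in the same way, we get $A^+_m\not\subset A_m^-$. This gives the first two strict inclusions.

For the last one, take $0\neq b\in\M_{-m}$. Since $\V$ is simple, $\V_m\cdot b=\V_0$. So $\V_m=A_m^-+A_m^+$ would imply $\V_0=A_0^-+A_0^+$. But the weight one space of $\V_0$ is spanned by $(\varpi_1)_{(-1)}\ket0$, and $S_\pm$ maps this vector to $-\kappa_\pm u_\pm\neq0$. This proves \eqref{chain}.

Thus $\V_m/\M_m$ has length at least three. By Lemma \ref{factors}, $\M_m$ has no composition factors besides those already found. In particular $\M_0$ has length two. It contains $\K^\fl$, which surjects onto $\K$ by \eqref{onto}. Hence $\M_0=\K^\fl=\K$.
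\end{proof}

\begin{remark}
By Corollary \ref{criterion}, $\K$ is not $C_2$-cofinite in type $A$. Hence no non-simple quotient of $\W^k(\mathfrak{sl}_n)$ is $C_2$-cofinite, and additional fields are necessary.
\end{remark}

Put $\X_0=\bL(s_0)\subset\M_0$ and $\X_m=\M_m$ for $m\neq0$, and let $\X=\bigoplus_m\X_m$.

\begin{prop}\label{ideal}
$\X$ is an ideal of $\M$ and a simple $\M$-module, and $\M/\X=\W_k$. Moreover $\X_m\cdot\X_{m'}=\X_{m+m'}$ for all $m,m'$.
\end{prop}

\begin{proof}
The $\X_m$ are pairwise non-isomorphic simple $\W^k$-modules. Each $\X_m\cdot\X_{m'}$ is a $\W^k$-submodule of $\M_{m+m'}$, and it is non-zero by \eqref{domain}. So it equals $\X_{m+m'}$ if $m+m'\neq0$. For $m\neq0$ we have
\[
\X_{-m}\cdot\X_m=\X_{-m}\cdot(\X_0\cdot\X_m)=\X_0\cdot(\X_{-m}\cdot\X_m)\subset\X_0,
\]
and clearly $\X_0\cdot\X_0\subset\X_0$. This proves the product formula and shows that $\X$ is an ideal with quotient $\K/\X_0=\W_k$. A non-zero submodule of $\X$ contains some $\X_m$, and hence all of them.
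\end{proof}

\subsection{$C_2$-cofiniteness}

The only left descent of $y_{r,0}$ is $s_0$, so $y_{r,0}\rho$ is dominant. By Theorem \ref{known}(3) and Proposition \ref{pieces}, every $\M_m$ is $C_1$-cofinite over $\W^k$.

\begin{lem}\label{large}
If $|m|$ is sufficiently large, then $\M_m\subset C_2(\M)$.
\end{lem}

\begin{proof}
We treat $m>0$, the other sign being the same. Write $\M_1=Z+C_1(\M_1)$, where $Z$ is a graded subspace with weights at most $\Delta$. By Proposition \ref{ideal}, $\M_m$ is spanned by the vectors
\begin{equation}\label{word}
u^1_{(j_1)}\cdots u^m_{(j_m)}\ket0,\qquad u^i\in\M_1\text{ homogeneous},\ j_i\in\Z .
\end{equation}

We claim that modulo $C_1(\M_m)$ it suffices to take all $u^i\in Z$. We use induction on $\sum\operatorname{wt}u^i$. Suppose $u^i=w_{(-l)}u$ with $w\in\W^k$ of positive weight and $l\geq1$. By the iterate formula, $u^i_{(j_i)}$ is a combination of operators $w_{(-l')}u_{(j)}$ with $l'\geq1$ and $u_{(j)}w_{(l')}$ with $l'\geq0$. Move $w_{(-l')}$ to the far left, where it gives an element of $C_1(\M_m)$. Move $w_{(l')}$ to the far right, where it kills $\ket0$. Each commutator is a sum of vectors \eqref{word} in which $u^i$ is replaced by $u$ and another $u^{i'}$ by $w_{(s)}u^{i'}$ with $s\geq0$. This lowers $\sum\operatorname{wt}u^i$ by $l+s\geq1$, and the claim follows.

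The vector \eqref{word} lies in $F^p\M$ with $p=\sum(-j_i-1)$. This number is its weight minus $\sum\operatorname{wt}u^i$. If the vector is non-zero and all $u^i\in Z$, then $p\geq h_m-m\Delta$. By \eqref{hm} this is at least $1$ for large $m$.

Hence $\M_m=C_1(\M_m)+(\M_m\cap C_2(\M))$ for large $m$. The modes $w_{(-l)}$ with $l\geq1$ preserve $C_2(\M)$, so induction on the weight gives $\M_m\subset C_2(\M)$.
\end{proof}

\begin{thm}\label{thmA}
In type $A$, the algebra $\M$ is $C_2$-cofinite.
\end{thm}

\begin{proof}
By Lemma \ref{large} and the $C_1$-cofiniteness of the $\M_m$, the algebra $R_\M$ is a finite module over $R_\K$. It remains to show that its support contains no point of $\operatorname{Spec}R_\K\subset\h/W$ other than $0$.

Let $\zeta\neq0$ represent such a point, chosen so that its centralizer is a standard Levi subalgebra $\mathfrak m$. By Proposition \ref{variety} and \eqref{onto}, we have $\K^{\mathfrak m}=\K=\K^\fl$. So $|\rho_{\mathfrak m}|=|\rho_\fl|$ by Proposition \ref{growth}. If $\mathfrak m$ has blocks of sizes $n_1,\dots,n_s$ with $s\geq2$, then $12|\rho_{\mathfrak m}|^2=\sum(n_i^3-n_i)$. This equals $(n-1)^3-(n-1)$ only for blocks of sizes $n-1$ and $1$. So after conjugation we may assume $\zeta\in\z$.

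The maximal ideal of $\W^k$ has the non-zero image $\X_0$ in $\Y^\fl$. By Proposition \ref{variety}, $\omega_\zeta$ does not vanish on $\X_0=\M_1\cdot\M_{-1}$. Choose $a\in\M_1$ and $b\in\M_{-1}$ with $\omega_\zeta(Y(a,z)b)\neq0$. By \eqref{shift},
\[
\omega_\zeta(Y(a,z)b)=e^{z(\zeta,\lambda)}f(z),
\]
where $f(z)$ is the vacuum coefficient of $Y(\sigma_\zeta a,z)\sigma_\zeta b$. This $f$ is a non-zero Laurent polynomial. Since $(\zeta,\lambda)\neq0$, the product contains arbitrarily high powers of $z$.

Hence $\omega_\zeta(a_{(-j)}b)\neq0$ for some $j\geq2$. The vector $a_{(-j)}b$ lies in $\K\cap C_2(\M)$. Its class in $R_\K$ annihilates $R_\M$ and does not vanish at $\zeta$. So $\zeta$ is not in the support.
\end{proof}

\section{Characters and logarithmic modules}\label{secLog}

We define a function $\varphi$ on $Q$ by
\[
\varphi(\gamma)=\tfrac12|\gamma|^2\quad\text{in types }D,E,\qquad
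\varphi(\gamma)=\tfrac12\sum_{i=1}^n\psi(\gamma_i)\quad\text{for }\mathfrak{sl}_n .
\]
Here $\psi(u)=u^2/(n-1)$ for $u\in(n-1)\Z$, and $\psi$ is linear between consecutive multiples of $n-1$. In all cases $\varphi$ is a positive multiple of $|\gamma|^2$ plus a periodic function.

We use the following form of modular invariance.

\begin{thm}[\cite{Mi,GZ}]\label{pseudo}
Let $V$ be a $C_2$-cofinite vertex operator algebra of CFT type. Then $\ch V(-1/\tau)$ is a linear combination of pseudo-traces of $q^{L_0-c/24}$ on grading-restricted generalized $V$-modules.
\end{thm}

The version without any assumption on the simple modules is in \cite{GZ}. A pseudo-trace on a module $M$ is a polynomial in $\tau$ whose coefficients are $q$-series. Its degree is less than the largest size of a Jordan block of $L_0$ on $M$.

\begin{thm}\label{main}
Let $\g$ be simply laced of rank at least two, and let $p_+,p_-\geq h$ be coprime. Then $\M=\M_{p_+,p_-}(\g)$ has the following properties.
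\begin{enumerate}
\item $\M$ is a $C_2$-cofinite vertex operator algebra of CFT type containing $\K$. There is a non-split exact sequence of $\M$-modules
\[
0\to\X\to\M\to\W_k(\g)\to0 .
\]
The ideal $\X$ is a simple module, and $\X\cdot\X=\X$.
\item The character of $\M$ is
\[
\ch\M(\tau)=\frac1{\eta(\tau)^\ell}\sum_{w\in W}\sum_{\gamma\in Q}\epsilon(w)\bigl(1-\varphi(\gamma)\bigr)\,
q^{|p_+p_-\gamma+p_-w\rho-p_+\rho|^2/2p_+p_-}.
\]
\item There is a grading-restricted generalized $\M$-module on which $L_0$ has a Jordan block of size at least three.
\end{enumerate}
\end{thm}

\begin{proof}
In types $D$ and $E$, statement (2) is \eqref{chDE}. In type $A$, formula \eqref{rA} and $\sum\gamma_i=0$ give
\[
r_{nM,0}(t_\gamma w)=\sum_{i=1}^n\bigl(\max(\gamma_i-M,0)-\max(-M,0)\bigr)=\frac12\sum_{i=1}^n\bigl(|\gamma_i-M|-|M|\bigr).
\]
Sum this over $M\in(n-1)\Z$, pairing $M$ with $-M$. The contribution of $\gamma_i$ is half of
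\[
|\gamma_i|+2\sum_{j\geq1}\max\bigl(|\gamma_i|-j(n-1),0\bigr)=\psi(\gamma_i).
\]
Since $n(n-1)$ is even, (2) follows from Propositions \ref{subreg} and \ref{pieces}.

By (2) and Lemma \ref{poisson}, $\ch\M(-1/\tau)$ is a polynomial of degree exactly two in $\tau$, with $q$-series as coefficients. The algebra $\M$ is $C_2$-cofinite by Theorems \ref{thmDE} and \ref{thmA}. So (3) follows from Theorem \ref{pseudo}.

The exact sequence in (1) holds by definition in types $D$ and $E$, and by Proposition \ref{ideal} in type $A$. It does not split, because $\X$ does not contain the weight zero vector $\ket0$, and this vector generates $\M$.

Finally, $\X\cdot\X$ is a submodule of the simple module $\X$. If it were zero, then $\X$ would be a module over the rational algebra $\W_k$. By Zhu's theorem \cite{Zhu}, $\ch\M(-1/\tau)$ would then have degree zero in $\tau$, a contradiction.
\end{proof}

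By Huang \cite{H}, the grading-restricted generalized $\M$-modules form a finite abelian category with a braided tensor product $\boxtimes$. It shares the following features with the rank one case studied in \cite{GRW,Na2}.

\begin{corollary}
The $\W_k(\g)$-modules form a tensor ideal in this category, and $\X\boxtimes L=0$ for every $\W_k(\g)$-module $L$. The category is not rigid.
\end{corollary}

\begin{proof}
Let $M$ be an $\M$-module, and let $\Phi$ be the intertwining operator from $M\otimes L$ to $M\boxtimes L$. Let $a\in\X$, $u\in M$ and $v\in L$. Since $Y(a,z)v=0$, locality gives $Y(a,z)\Phi(u,x)v=0$. So $\X$ acts trivially on $M\boxtimes L$.

The iterate formula then gives $\Phi(a_{(j)}u,x)v=0$ for all $j$. Taking $M=\X=\X\cdot\X$, we get $\X\boxtimes L=0$.

In a rigid category of this kind the unit object is semisimple \cite[Theorem 4.3.8]{EGNO}, whereas $\M$ is not.
\end{proof}

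\begin{remark}
For $(p_+,p_-)=(h,h+1)$ the central charge is zero and $\W_k(\g)=\C$, so $\X$ is the sum of the positive weight spaces of $\M$. Thus the $c=0$ triplet algebra $\W_{2,3}$ is the first member of an $ADE$ series of $C_2$-cofinite logarithmic algebras with $c=0$.
\end{remark}

\end{document}
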